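\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{remark}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\F}{\mathbb F}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sd}{\mathsf d}
\newcommand{\Ob}{{\overline\Omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\R^{d\times d}_{\mathrm{sym}}}
\newcommand{\Symp}{\R^{d\times d}_{\mathrm{sym},+}}
\newcommand{\pair}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
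\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On the equivalence of generalized solutions and limits of weak solutions for the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Energy-variational, dissipative weak and measure-valued solutions to the incompressible Euler equations are known to be equivalent. We show that, on the torus and in bounded $C^3$ domains, they are exactly the limits of weak solutions that have the same initial datum and whose energy is nonincreasing apart from at most one instant. Every measure-valued solution is generated by such a sequence. In Lipschitz domains, the characterization of energy-variational solutions persists if all test functions with bounded symmetric gradient are admitted, and it can fail otherwise. As a consequence, every solenoidal $L^2$ datum in a bounded Lipschitz domain has a global weak solution that satisfies the energy inequality between any two times. For the isentropic Euler system on the torus, the characterization holds if and only if $\gamma\le 1+2/d$, and in this range we obtain the same existence result for all data of finite energy.
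\end{abstract}

\section{Introduction}

A bound on the energy does not suffice to pass to the limit in the nonlinear terms of the Euler equations. Their global existence theory has therefore been built on concepts that are wider than that of a weak solution. DiPerna and Majda~\cite{DM} described oscillations and concentrations by measure-valued solutions, which obey a weak-strong uniqueness principle~\cite{BDS}. Dissipative weak solutions retain only the mean flow and a Reynolds defect, see~\cite{BFH}, and energy-variational solutions~\cite{EL} retain only the mean flow and a scalar energy. Eiter, Lasarzik and Wiedemann~\cite[Thm.~3.5]{ELW} proved that these three concepts agree for incompressible flow in a bounded Lipschitz domain.

It is then natural to ask how this common class is related to the weak solutions of the same initial value problem. Using the convex integration method of De Lellis and Sz\'ekelyhidi~\cite{DS}, Sz\'ekelyhidi and Wiedemann~\cite{SW} showed that every admissible measure-valued solution in $\R^d$ is generated by admissible weak solutions. Their construction changes the initial datum, and it compares the energy only with its initial value. Very recently, Demmel and Wiedemann~\cite{DW} constructed, for every solenoidal $L^2$ datum on the torus, a weak solution whose energy never exceeds the initial one. They leave open the case of a domain with boundary, where the defect may concentrate on the wall, as well as the energy inequality between arbitrary times. For the isentropic system, global admissible weak solutions were obtained for dense sets of data by Chen, Vasseur and Yu~\cite{CVY}, under the condition $\gamma\le1+2/d$, and by Boutros and Markfelder~\cite{BM}.

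In the first part of this article, we add a further statement to the equivalence of~\cite{ELW}, see Theorem~\ref{thm:main}. On the torus and in $C^3$ domains, the generalized solutions are precisely the limits of weak solutions with the \emph{same} datum and with monotone energy, up to one exceptional instant. Moreover, each measure-valued solution is generated in this way, including its concentrations on the boundary. In an arbitrary bounded Lipschitz domain, these limits are precisely the energy-variational solutions for a larger space of test functions, and an example shows that this enlargement cannot be avoided. The two questions from~\cite{DW} mentioned above are answered in Corollary~\ref{cor:ex}.

The second part concerns the isentropic Euler system on the torus. Here measure-valued solutions need not be generated by weak solutions~\cite{GW}, so we work with the mean flow and the energy. We prove that the analogous equivalence holds if and only if $\gamma\le1+2/d$. For these exponents, it provides global weak solutions with nonincreasing energy for all data of finite energy, with vacuum allowed.

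Our construction shares three devices with~\cite{DW}: gaining energy by mixing a solution with a restarted one, mollifying at a time-dependent scale, and oscillating along the top eigenvector of the Reynolds stress. We restart at a sequence of times that accumulates at the first appearance of a defect, which allows us to prescribe the energy at every later time. At the boundary, we replace the mollification of the stress by a duality argument, which is a Hilbert space variant of~\cite[Lem.~2.4]{ELW}. The generation of prescribed Young measures by laminates follows~\cite{SW}.

Section~\ref{sec:prelim} collects the notation and the auxiliary results on stresses, test functions and oscillations. The main theorem is stated in Section~\ref{sec:incomp} and proved there, except for the counterexample, which is the subject of Section~\ref{sec:rough}. Section~\ref{sec:comp} deals with the isentropic system.

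\section{Notation and preliminaries}\label{sec:prelim}

Throughout, $d\ge2$, $0<T<\infty$, and $\Omega$ is the torus $\T^d=\R^d/\mathbb Z^d$ or a bounded Lipschitz domain in $\R^d$. We call $\Omega$ \emph{regular} if it is the torus or has a $C^3$ boundary. Symmetric matrices are ordered as quadratic forms, $|A|$ is the spectral norm, and $A_-$ is the negative part of $A$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. On bounded subsets of $L^p(\Omega)$, $1<p<\infty$, the weak topology is induced by
\[
\|w\|_*:=\sup\Big\{\int_\Omega w\cdot\psi\dd x\ \Big|\ \|\psi\|_{C^1(\Ob)}\le1\Big\}.
\]
Convergence in the space $C_w([0,T];L^p)$ of weakly continuous functions means boundedness together with uniform convergence in $\|\cdot\|_*$.

Let $H=L^2_\sigma(\Omega)$ be the $L^2$-closure of the solenoidal fields in $C_c^\infty(\Omega;\R^d)$. We write $D\varphi=(\nabla\varphi)_{\mathrm{sym}}$ and $\K(\varphi)=2\|(D\varphi)_-\|_\infty$, and we use the test spaces
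\[
\V:=\{\varphi\in C^1(\Ob;\R^d)\mid \dv\varphi=0,\ \varphi\cdot n=0\text{ on }\partial\Omega\}
\ \subset\ \W:=\{\varphi\in H\mid D\varphi\in L^\infty\}.
\]
The space $\NN:=\{\varphi\in H\mid D\varphi=0\}\subset\V$ consists of rigid motions. Since $D\varphi$ is trace-free, and by Korn's inequality, all $\varphi\in H$ satisfy
\begin{equation}\label{eq:korn}
\|D\varphi\|_\infty\le\tfrac{d-1}2\K(\varphi),\qquad
\inf_{\psi\in\NN}\|\varphi-\psi\|_{W^{1,p}}\le C_p\|D\varphi\|_p\quad(2\le p<\infty).
\end{equation}
For $\varphi\in\W$ and $A\in L^1(\Omega;\Sym)$ we set
\[
L_\varphi(A):=\int_\Omega A:\big(D\varphi+\tfrac12\K(\varphi)I_d\big)\dd x .
\]
Then $|L_\varphi(A)|\le C\K(\varphi)\|A\|_1$. The matrix in brackets is positive semidefinite, so $v\mapsto L_\varphi(v\otimes v)$ is nonnegative, convex and weakly lower semicontinuous on $H$.

A \emph{Young measure} is a triple $\sigma=(\nu^o,\lambda,\nu^\infty)$ consisting of measurable families of probability measures $\nu^o_x$ on $\R^d$ and $\nu_x^\infty$ on $\mathcal S^{d-1}$ and a nonnegative measure $\lambda$ on $\Ob$, such that the second moment
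\[
M:=\langle\nu^o,\xi\otimes\xi\rangle\dd x+\langle\nu^\infty,\theta\otimes\theta\rangle\lambda
\]
is a finite measure. Its barycenter is $\langle\nu^o,\xi\rangle$ and its energy is $\frac12\tr M(\Ob)$. Let $\F$ be the set of integrands $f(x,t,\xi)=(1+|\xi|^2)P\big(x,t,\frac{\xi}{1+|\xi|}\big)$ with $P$ Lipschitz on $\Ob\times[0,T]\times\overline{B_1(0)}$. They satisfy
\begin{equation}\label{eq:flip}
|f(x,t,\xi)-f(x,t,\xi')|\le C_f(1+|\xi|+|\xi'|)|\xi-\xi'|.
\end{equation}
Convergence, convex combinations and averages of Young measures refer to the pairing
\[
\pair{\sigma,f(t)}:=\int_\Omega\langle\nu^o_x,f(x,t,\cdot)\rangle\dd x+\int_\Ob\langle\nu_x^\infty,P(x,t,\cdot)\rangle\dd\lambda .
\]
A bounded sequence $(v_k)\subset L^\infty(0,T;H)$ \emph{generates} a family $(\sigma_t)$ of bounded energy if $\int_0^T\!\int_\Omega f(x,t,v_k)\dd x\dd t\to\int_0^T\pair{\sigma_t,f(t)}\dd t$ for all $f\in\F$. By density, it suffices to check countably many $f$, and the convergence extends to all continuous $P$. We call $\sigma$ \emph{simple} if $\lambda=0$ and $\nu^o_x$ is constant and finitely supported on each of finitely many disjoint closed cubes in $\Omega$, and equal to $\delta_0$ elsewhere.

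The first lemma produces a stress that is continuous inside $\Omega$ and does not charge the boundary, at an arbitrarily small cost in energy. In this section, $I$ is a bounded open interval.

\begin{lem}[Continuous Reynolds stresses]\label{lem:stress}
Let $g\in C(I;C^1(\Ob;\R^d))$ and $A\in C(I;C^1(\Ob;\Sym))$, and let $\zeta<\bar\zeta$ be continuous functions on $I$. Assume that
\[
\ell_t(\varphi):=\int_\Omega g(t)\cdot\varphi-A(t):D\varphi\dd x\ge-\K(\varphi)\zeta(t)\qquad\text{for all }\varphi\in\W,\ t\in I.
\]
Then there is a positive definite $R\in C(\Omega\times I;\Sym)\cap C(I;L^1)$ such that
\[
\ell_t(\varphi)=\int_\Omega R(t):D\varphi\dd x,\qquad \frac12\int_\Omega\tr R(t)\dd x=\bar\zeta(t)\qquad\text{for all }\varphi\in\W,\ t\in I.
\]
\end{lem}

\begin{proof}
Testing with $\pm\varphi$ shows that $\zeta\ge0$ and that $\ell_t$ vanishes on $\NN$. After increasing $\zeta$ we may assume $\zeta>0$. By~\eqref{eq:korn}, $X=(H\cap H^1)/\NN$ is a Hilbert space with the product $\int_\Omega D\varphi:D\psi\dd x$, and $\ell\in C(I;X^*)$. We identify a matrix field $B$ with the functional $\varphi\mapsto\int_\Omega B:D\varphi\dd x$.

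We claim that $\ell_t$ lies in the $X^*$-closure of the convex set of all $B\in C_c^\infty(\Omega;\Symp)$ with $\frac12\int_\Omega\tr B\dd x\le\zeta(t)$. Otherwise, the separation theorem gives $\varphi\in X$ with
\[
\ell_t(\varphi)<\inf_B\int_\Omega B:D\varphi\dd x=-\K(\varphi)\zeta(t).
\]
In particular, $\K(\varphi)$ is finite. Hence $\varphi\in\W$ by~\eqref{eq:korn}, which contradicts the assumption.

Let $\delta\in C(I)$ be positive. The claim and a locally finite partition of unity in time give $B\ge0$, smooth on $\Ob\times I$, with $\|\ell_t-B(t)\|_{X^*}\le\delta(t)$ and $\frac12\int_\Omega\tr B\dd x\le\zeta+\delta$. Let $\psi\in C(I;X)$ be the Riesz representative of $\ell-B$. In $\Omega$ it solves the Stokes system
\[
-\tfrac12\Delta\psi+\nabla p=g+\dv(A+B),\qquad\dv\psi=0,
\]
so $D\psi\in C(\Omega\times I)$ by interior regularity. Set $R:=B+D\psi+(|D\psi|+c(t))I_d$. For $c=0$, this matrix is positive semidefinite and $\frac12\int_\Omega\tr R\dd x\le\zeta+C\delta$, which is less than $\bar\zeta$ for a suitable $\delta$. The trace condition therefore determines a continuous function $c>0$. Multiples of $I_d$ do not contribute to $R:D\varphi$, so $R$ represents $\ell$.
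\end{proof}

If $\partial\Omega$ is of class $C^3$, let $\sd$ be the signed distance, positive outside $\Omega$. Near $\partial\Omega$ we set $n=\nabla\sd$, $S=\nabla^2\sd$, $Q=I_d-2n\otimes n$, and we let $r(x)=x-2\sd(x)n(x)$ be the reflection. For $\varphi\in\W$ define $D^\sharp\varphi=D\varphi$ in $\Omega$ and $D^\sharp\varphi=Q(D\varphi\circ r)Q$ outside. On the torus, $D^\sharp\varphi=D\varphi$. Let $\eta_\eps$ be a standard radial mollifier.

\begin{lem}[Approximation of test functions]\label{lem:test}
Let $\Omega$ be regular. For $\varphi\in\W$ and small $\eps>0$ there is $\varphi^\eps\in\V$ with
\[
\|\varphi^\eps-\varphi\|_\infty+\|D\varphi^\eps-\eta_\eps*D^\sharp\varphi\|_\infty\le C\eps^{1/16}\|D\varphi\|_\infty .
\]
In particular, $D\varphi^\eps\to D\varphi$ boundedly a.e., and $\limsup_{\eps\to0}\K(\varphi^\eps)\le\K(\varphi)$.
\end{lem}

\begin{proof}
On the torus take $\varphi^\eps=\eta_\eps*\varphi$. Otherwise, we subtract an element of $\NN$ and normalize, so that $\|D\varphi\|_\infty\le1$ and $\|\varphi\|_{W^{1,4d}}+\|\varphi\|_{C^{3/4}}\le C$. We extend $\varphi$ to the outside by $(Q+2\sd S)\psi$, where $\psi=\varphi\circ r$. The extension is continuous because $\varphi\cdot n=0$ on $\partial\Omega$. As $Sn=0$, the function $u=\varphi\cdot n$ satisfies $u\circ r=-u$ and $|u|\le C|\sd|^{3/4}$. Using $\nabla r=Q-2\sd S$, we find outside $\Omega$ that
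\[
\nabla\varphi=Q(\nabla\varphi\circ r)Q+2(S\psi\otimes n-n\otimes S\psi)-2(n\cdot\psi)S+O\big(\sd(1+|\nabla\varphi\circ r|)\big).
\]
The second term is skew-symmetric. By H\"older's inequality, the mean of $|D\varphi-D^\sharp\varphi|$ over any ball $B_\eps(x)$ with $x\in\Ob$ is thus $O(\eps^{3/4})$. Since $D^\sharp\varphi$ is trace-free, $\varphi_\eps=\eta_\eps*\varphi$ satisfies
\[
\|\varphi_\eps-\varphi\|_\infty+\|D\varphi_\eps-\eta_\eps*D^\sharp\varphi\|_\infty\le C\eps^{3/4},\qquad\|\dv\varphi_\eps\|_{C^{1/8}(\Ob)}\le C\eps^{5/8}.
\]
For $x\in\partial\Omega$, the oddness of $u$ gives
\begin{align*}
\varphi_\eps(x)\cdot n(x)={}&\frac12\int u(y)\big[\eta_\eps(x-y)-\eta_\eps(x-r(y))|\det\nabla r(y)|\big]\dd y\\
&+\int\eta_\eps(x-y)\,\varphi(y)\cdot(n(x)-n(y))\dd y .
\end{align*}
The square bracket is $O(\eps^{1-d})$, because $r(y)-x=Q(x)(y-x)+O(\eps^2)$ on its support. In the second integral, the leading term $\varphi(x)\cdot S(x)(x-y)$ integrates to zero. Both integrals are therefore $O(\eps^{7/4})$. Interpolation with the bound $\|\varphi_\eps\cdot n\|_{C^2(\partial\Omega)}\le C\eps^{-5/4}$ yields $\|\varphi_\eps\cdot n\|_{C^{1,1/8}(\partial\Omega)}\le C\eps^{1/16}$. By the Schauder estimate for the Neumann problem (cf.~\cite[Sec.~6.7]{GT}), the solution of $\Delta q=\dv\varphi_\eps$, $\partial_nq=\varphi_\eps\cdot n$ satisfies $\|\nabla q\|_{C^{1,1/8}(\Ob)}\le C\eps^{1/16}$. We take $\varphi^\eps=\varphi_\eps-\nabla q$.
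\end{proof}

By duality, this allows us to move concentrations away from the boundary.

\begin{lem}[Approximation of Young measures]\label{lem:simple}
Let $\Omega$ be regular, and let $\sigma$ be a Young measure with barycenter $v$ and second moment $M$. Let $g\in L^2$ satisfy $\int_\Ob D\varphi:\mathrm dM=\int_\Omega g\cdot\varphi\dd x$ for all $\varphi\in\V$. Then there are simple Young measures $\sigma_k\to\sigma$ whose barycenters converge to $v$ in $L^2$ and whose second moments $M_k$ satisfy
\begin{equation}\label{eq:simple}
\Big|\int_\Omega M_k:D\varphi-g\cdot\varphi\dd x\Big|\le\frac1k\K(\varphi)\qquad\text{for all }\varphi\in\W .
\end{equation}
\end{lem}

\begin{proof}
We first show that $QMQ=M$ on $\partial\Omega$. Let $A$ be a smooth skew-symmetric matrix field, and let $h\in C_c^\infty(\R)$ with $h(s)=s^2/2$ near $0$. The fields $\dv(\eps^2h(\sd/\eps)A)$ belong to $\V$ and tend to zero uniformly, and their gradients equal $h''(\sd/\eps)An\otimes n+O(\eps)$. In the limit we obtain $\int_{\partial\Omega}(An\otimes n):\mathrm dM=0$. Hence $Mn$ is parallel to $n$ on $\partial\Omega$, which is the claim.

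For a measure $\mu$ on $\Ob$, let $T_\eps\mu$ be the image of $(\eta_\eps*\mu)\dd x$ under the map that equals the identity in $\Omega$ and $r$ outside. This measure has a bounded density. By Lemma~\ref{lem:test}, uniformly in $\K(\varphi)\le1$,
\[
\int_\Omega g\cdot\varphi\dd x=\int D^\sharp\varphi:(\eta_\eps*M)\dd x+o(1)=\int_\Omega D\varphi:T_\eps M\dd x+o(1).
\]
In the second step we used that $Q(\eta_\eps*M)Q-\eta_\eps*M\to0$ in $L^1(\R^d\setminus\Omega)$. For the part of $M$ on $\partial\Omega$, this follows from the first paragraph and the continuity of $Q$. For the part in $\Omega$, it holds because its mass within distance $\eps$ of $\partial\Omega$ tends to zero.

Now keep $\nu^o$ and apply $T_\eps$, in the variable $x$, to the measure $\nu^\infty_x\otimes\lambda$. This gives Young measures $(\nu^o,\lambda_\eps(x)\dd x,\nu^{\infty,\eps})\to\sigma$ with bounded $\lambda_\eps$. Their second moments differ from $T_\eps M$ by $o(1)$ in $L^1$, since $T_\eps$ converges strongly to the identity on $L^1(\Omega)$. For fixed $\eps$, replace such a triple by the pure oscillation measure
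\[
\big(1-\Lambda^{-2}\lambda_\eps(x)\big)\nu_x^o+\Lambda^{-2}\lambda_\eps(x)\,(\theta\mapsto\Lambda\theta)_\#\nu_x^{\infty,\eps},\qquad\Lambda\to\infty .
\]
Finally, approximate this measure by simple ones in $L^2(\Omega)$ with respect to the quadratic Wasserstein distance. In each of the last two steps the Young measures converge, the barycenters converge in $L^2$, and the second moments converge in $L^1$. A diagonal sequence has the required properties.
\end{proof}

We turn to convex integration. A \emph{perturbation} is a pair $(w,N)\in C_c^\infty(\Omega\times I;\R^d\times\Sym)$ with
\[
\dv w=0,\qquad\partial_tw+\dv N=0,\qquad\int_\Omega N(t)\dd x=0\quad\text{for all }t.
\]
If $\partial_tw+\dv N$ is only the gradient of a function in $C_c^\infty(\Omega\times I)$, we speak of a \emph{perturbation up to a pressure}. We use the following localized plane waves, compare~\cite{DS} and~\cite[Lem.~4]{DW}. For $a,u\in\R^d$ and a unit vector $\omega\perp a$, consider the vector-valued operators
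\[
X_a=a(\omega\cdot\nabla)-\omega(a\cdot\nabla),\qquad Y_u=u(\omega\cdot\nabla)-\omega(\partial_t+u\cdot\nabla).
\]
Since $\dv X_a=0$ and $\dv Y_u=-(\omega\cdot\nabla)\partial_t$, every $\Phi\in C_c^\infty(\Omega\times I)$ gives a perturbation $w=X_a(\omega\cdot\nabla)\Phi$, $N=(X_a\otimes Y_u+Y_u\otimes X_a)\Phi$. Let $h$ be smooth and periodic with mean zero, let $h_2$ be periodic with $h_2''=h$, and let $\chi$ be a cut-off function, supported in a coordinate cube if $\Omega=\T^d$. The choice $\Phi=\Lambda^{-2}\chi\, h_2(\Lambda\omega\cdot(x-ut))$ yields
\begin{equation}\label{eq:wave}
(w,N)=\chi\,h\big(\Lambda\omega\cdot(x-ut)\big)\,(a,\ a\otimes u+u\otimes a)+O(\Lambda^{-1}),\qquad\sup_t\|w(t)\|_*=O(\Lambda^{-1}).
\end{equation}
The first error term vanishes where $\chi$ is locally constant.

We call $(\rho,m,R)$ a \emph{strict triple} if all three fields are continuous on $\Omega\times I$, the density $\rho>0$ and $1/\rho$ are bounded locally in time, $m\in C(I;L^2)$, and $R\in C(I;L^1)$ is positive definite. Adding $(w,N)$ to $(m,\frac{m\otimes m}\rho+R)$ amounts to replacing $m$ and $R$ by
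\begin{equation}\label{eq:update}
m^+=m+w,\qquad R^+=R+N-\rho^{-1}(m\otimes w+w\otimes m+w\otimes w).
\end{equation}
This leaves $\int_\Omega|m|^2/\rho+\tr R\dd x$ unchanged at every time. The next lemma combines the control at every time from~\cite{DS} with the general stresses treated in~\cite{CVY,DW}.

\begin{lem}[Convex integration]\label{lem:ci}
Let $(\rho,m,R)$ be a strict triple and let $\delta\in C(I)$ be positive. Then there is a measurable $\hat m\colon I\to L^2$ such that, for every $t\in I$, we have $\hat m-m\in H$, $\|\hat m-m\|_*\le\delta$ and
\[
\int_\Omega\frac{|\hat m|^2}\rho\dd x=\int_\Omega\frac{|m|^2}\rho+\tr R\dd x,\qquad\int_\Omega\frac{|\hat m-m|^2}\rho\dd x\le\int_\Omega\tr R\dd x+\delta .
\]
Moreover, for all $s<t$ in $I$ and all $\varphi\in W^{1,1}(\Omega;\R^d)$ with $D\varphi\in L^\infty$,
\begin{equation}\label{eq:ci}
\int_\Omega(\hat m-m)\cdot\varphi\dd x\Big|_s^t=\int_s^t\!\!\int_\Omega\Big(\frac{\hat m\otimes\hat m}\rho-\frac{m\otimes m}\rho-R\Big):D\varphi\dd x\dd\tau .
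\end{equation}
\end{lem}

\begin{proof}
We first describe one step. Let $\Omega'\times I'\subset\Omega\times I$ be compact. From a fine grid, take finitely many smooth $\chi_j\ge0$, $j\geq1$, supported in a fixed compact neighborhood of this set, such that $\sum\chi_j\le1$ with equality on $\Omega'\times I'$, and at most $2^{d+1}$ of them are nonzero at any point. At some point of the support of $\chi_j$, let $u_j=m/\rho$ and let $a_j$ be a top eigenvector of $R$ with $|a_j|^2=\frac12\rho|R|$. Let $(w,N)$ be the sum of the waves~\eqref{eq:wave} with the data $\chi_j,a_j,u_j$, profile $h=\sin$ and frequencies $j\Lambda$.

By the Cauchy--Schwarz inequality, $w\otimes w\le\sum\chi_ja_j\otimes a_j+O(\Lambda^{-1})$, and $a_j\otimes a_j\le\frac12\rho R$ at the chosen point. Hence $R^+\ge R/4$ if first the grid is fine enough and then $\Lambda$ is large enough. As $\Lambda\to\infty$, the Riemann--Lebesgue lemma gives, uniformly in $t$,
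\[
\int_\Omega\tr(R-R^+)\dd x=\int_\Omega\frac{2m\cdot w+|w|^2}\rho\dd x\to\frac12\int_\Omega\sum_j\chi_j^2\frac{|a_j|^2}\rho\dd x,
\]
because distinct waves have frequencies of distinct modulus. For $t\in I'$ and a fine grid, the limit is at least $c\int_{\Omega'}\tr R\dd x$ with $c=2^{-d-4}/d$.

We iterate this step, starting from $(m_0,R_0)=(m,R)$. Let $(I_k)$ be increasing compact intervals that exhaust $I$. In step $k$ we take $I'=I_k$, and $\Omega'$ so large that $\int_{\Omega\setminus\Omega'}\tr R_k\dd x\le2^{-k}$ on $I_k$. We obtain strict triples $(\rho,m_k,R_k)$ with $m_{k+1}=m_k+w_k$ and
\begin{gather*}
\int_\Omega\tr R_{k+1}\dd x\le(1-c)\int_\Omega\tr R_k\dd x+2^{1-k}\quad\text{on }I_k,\\
\|w_k\|_*+\max_{j\le k}\Big|\int_\Omega\frac{w_k\cdot m_j}\rho\dd x\Big|\le2^{-k-2}\delta\quad\text{on }I .
\end{gather*}
Thus $R_k(t)\to0$ in $L^1$ for every $t$. For $l>j$ we have
\[
\int_\Omega\frac{|m_l-m_j|^2}\rho\dd x=\int_\Omega\tr(R_j-R_l)\dd x-2\sum_{k=j}^{l-1}\int_\Omega\frac{w_k\cdot m_j}\rho\dd x\le\int_\Omega\tr R_j\dd x+2^{-j}\delta .
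\]
Therefore $m_k(t)$ converges in $L^2$ for every $t$, and the limit $\hat m(t)$ has the stated properties. The identity~\eqref{eq:ci} holds for $m_k$ with $m_k\otimes m_k/\rho+R_k$ in place of $\hat m\otimes\hat m/\rho$, and it passes to the limit by dominated convergence in time.
\end{proof}

\begin{lem}[Prescribed oscillations]\label{lem:lam}
Let $(1,v,R)$ be a strict triple with $I\subset(0,T)$, let $G\subset\Omega\times I$ be a closed box, and let $\mu$ be a finitely supported probability measure on $\R^d$ with mean zero and covariance $\Gamma<R$ on $G$. Given $\delta>0$ and finitely many $f_i\in\F$, there is a perturbation up to a pressure, supported in $G$, such that $R^+>0$, $\sup_t\|w(t)\|_*\le\delta$ and
\[
\Big|\int_Gf_i(x,t,v+w)-\langle\mu,f_i(x,t,v+\cdot)\rangle\dd x\dd t\Big|\le\delta .
\]
\end{lem}

\begin{proof}
Up to a pressure, every $(a,A)\in\R^d\times\Sym$ can serve as the amplitude in~\eqref{eq:wave}. Indeed, let $\omega\perp a$ be a unit eigenvector of the compression of $A$ to $a^\perp$, so that $A\omega=q\omega+ca$ with $q,c\in\R$. The matrix $A-qI_d-c(a\otimes\omega+\omega\otimes a)$ annihilates $\omega$, so it equals $\sum\beta_lb_l\otimes b_l$ with $b_l\perp\omega$. We take $u=c\omega$ and add $\sum\beta_l(X_{b_l}\otimes X_{b_l})\Phi+q(\omega\cdot\nabla)^2\Phi\,I_d$ to $N$.

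Next, let $\sum_{j=1}^Jp_jz_j=0$ be a convex combination in $\R^d\times\Sym$ with $p_j>0$, and let $O\subset G$ be open. We claim that there is a perturbation up to a pressure, supported in $O$, with the following properties to any given accuracy: $\sup_t\|w(t)\|_*$ is small, its values are close to the convex hull of the $z_j$, and it equals $z_j$ on disjoint open sets of measure close to $p_j|O|$. For $J=1$ take zero. For $J>1$ let $z'=(1-p_1)^{-1}\sum_{j\ge2}p_jz_j$. We use a wave with amplitude $z_1-z'$, with $\chi=1$ on most of $O$, and with a profile in $[-p_1,1-p_1]$ that takes the two extreme values on most of its period. On the open set where this wave equals $z'$, we add the perturbation obtained by induction for the points $z_j-z'$, $j\ge2$. This proves the claim.

Write $\mu=\sum p_j\delta_{a_j}$, and divide $G$ into small boxes. On each of them $v$ is close to a constant $u$, and we apply the claim to
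\[
z_j=(a_j,\ a_j\otimes a_j+a_j\otimes u+u\otimes a_j-\Gamma).
\]
The concave map $(w,N)\mapsto\Gamma+N-u\otimes w-w\otimes u-w\otimes w$ vanishes at the $z_j$, so it is positive semidefinite on their convex hull. By~\eqref{eq:update}, we get $R^+\ge R-\Gamma$ up to an arbitrarily small uniform error. Since $w$ is bounded independently of the subdivision, the last assertion follows from uniform continuity.
\end{proof}

\section{The incompressible Euler equations}\label{sec:incomp}

For $v_0\in H$ we study the problem
\begin{equation}\label{eq:euler}
\partial_tv+\dv(v\otimes v)+\nabla p=0,\quad\dv v=0\ \text{ in }\Omega\times(0,T),\qquad v\cdot n|_{\partial\Omega}=0,\qquad v(0)=v_0,
\end{equation}
with the energy $\E(v)=\frac12\|v\|_2^2$. In the following definitions, $v\in C_w([0,T];H)$ satisfies $v(0)=v_0$, the function $E\colon[0,T)\to[0,\infty)$ is nonincreasing and right-continuous, and the relations are required for all $0\le s<t\le T$.

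\begin{dfn}\label{def:ev}
Let $\mathcal X\in\{\V,\W\}$. The pair $(v,E)$ is an \emph{$\mathcal X$-energy-variational solution} to~\eqref{eq:euler} if $\E(v)\le E$ on $[0,T)$ and
\begin{equation}\label{eq:ev}
\int_\Omega v\cdot\varphi\dd x\Big|_s^t\ge\int_s^t\Big(\int_\Omega v\otimes v:D\varphi\dd x+\K(\varphi)[\E(v)-E]\Big)\dd\tau\qquad\text{for all }\varphi\in\mathcal X .
\end{equation}
The integrand on the right-hand side equals $L_\varphi(v\otimes v)-\K(\varphi)E$.
\end{dfn}

\begin{dfn}\label{def:other}
Consider the identity
\begin{equation}\label{eq:M}
\int_\Omega v\cdot\varphi\dd x\Big|_s^t=\int_s^t\!\!\int_\Ob D\varphi:\mathrm dM_\tau\dd\tau .
\end{equation}
We call $v$ a \emph{weak solution} if~\eqref{eq:M} holds with $M=v\otimes v\dd x$ for all $\varphi\in\W$. The pair $(v,E)$ is a \emph{dissipative weak solution} if~\eqref{eq:M} holds for all $\varphi\in\V$ with weakly* measurable measures $M_t\ge v(t)\otimes v(t)\dd x$ such that $\frac12\tr M_t(\Ob)\le E(t)$ a.e. A \emph{measure-valued solution} belonging to $(v,E)$ is a measurable family $(\sigma_t)$ of Young measures with barycenter $v(t)$ and energy $E(t)$ for a.e.~$t$, whose second moments satisfy~\eqref{eq:M} for all $\varphi\in\V$.
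\end{dfn}

\begin{remark}\label{rem:def}
The three concepts based on $\V$ are those of~\cite[Def.~3.1--3.3]{ELW}, written for the weakly continuous representative of $v$ and the right-continuous representative of $E$. The formulation in~\cite{ELW} uses time-dependent test functions and includes the term $E|_s^t$ in the variational inequality. It implies~\eqref{eq:ev} by scaling $\varphi$. Conversely, one recovers it by freezing the test function on the intervals of a partition, summing~\eqref{eq:ev}, and refining the partition. The same applies to~\eqref{eq:M}. Since $\V\subset\W$, our weak solutions are weak solutions in the usual sense.
\end{remark}

\begin{thm}\label{thm:main}
For $v_0$, $v$ and $E$ as above, consider the following statements.
\begin{enumerate}[label=(\roman*)]
\item\label{i} $(v,E)$ is a $\V$-energy-variational solution.
\item\label{ii} $(v,E)$ is a dissipative weak solution.
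\item\label{iii} There is a measure-valued solution belonging to $(v,E)$.
\item\label{iv} $(v,E)$ is a $\W$-energy-variational solution.
\item\label{v} There are $t_*\in[0,T]$ and weak solutions $v_k$ with $v_k(0)=v_0$ such that $\E(v_k)\le E(0)$ on $[0,T]$, the function $\E(v_k)$ is nonincreasing on $[0,T]\setminus\{t_*\}$, and
\[
v_k\to v\ \text{ in }C_w([0,T];H),\qquad\E(v_k(t))\to E(t)\ \text{ for a.e. }t .
\]
\end{enumerate}
Then the following holds.
\begin{enumerate}[label=(\alph*)]
\item On the torus and in every bounded Lipschitz domain, \ref{iv} and~\ref{v} are equivalent, and they imply~\ref{i}--\ref{iii}.
\item If $\Omega$ is regular, all five statements are equivalent, and every measure-valued solution belonging to $(v,E)$ is generated by a sequence as in~\ref{v}.
\item There is a bounded Lipschitz domain in $\R^4$ in which~\ref{i} does not imply~\ref{v}, even for $E\equiv\E(v_0)$. This remains so if the $v_k$ may have arbitrary initial data and are tested only with $\V$.
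\end{enumerate}
\end{thm}

The equivalence of~\ref{i}, \ref{ii} and~\ref{iii} is~\cite[Thm.~3.5]{ELW}, whose proof also applies on the torus. For the remaining assertions we need two lemmas. The first one records standard properties for the test space $\W$.

\begin{lem}\label{lem:basic}
The $\W$-energy-variational solutions have the following properties.
\begin{enumerate}[label=(\alph*)]
\item On any interval where $\E(v)=E$, the function $v$ is a weak solution. Every weak solution satisfies~\eqref{eq:ev} with $E$ replaced by $\E(v)$.
\item For each $\varphi\in\W$ and uniformly bounded energies, \eqref{eq:ev} is preserved under countable convex combinations, under concatenation in time, and under convergence of $v$ in $C_w([0,T];H)$ and of $E$ almost everywhere.
\item For every $v_0\in H$ there is a solution with $E\equiv\E(v_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), test with $\pm\varphi$. Part (b) follows from the convexity and lower semicontinuity of $L_\varphi(v\otimes v)$ and Fatou's lemma. For (c), let $(\varphi_j)$ be an $H^1$-dense sequence in $\{\varphi\in\W\mid\K(\varphi)\le1\}$. Its span is dense in $H$. The Galerkin approximations in $\operatorname{span}(\varphi_1,\dots,\varphi_k)$ conserve energy, because $u\in\W$ implies $|u|^2\in H^1$ and hence $\int_\Omega u\cdot\nabla|u|^2\dd x=0$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C_w([0,T];H)$ to some $v$ with $v(0)=v_0$ and $\E(v)\le\E(v_0)$. Lower semicontinuity gives
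\[
\int_\Omega v\cdot\varphi_j\dd x\Big|_s^t\ge\int_s^t\Big(\int_\Omega v\otimes v:\big(D\varphi_j+\tfrac12I_d\big)\dd x-\E(v_0)\Big)\dd\tau .
\]
This extends to all $\varphi\in\W$ with $\K(\varphi)\le1$ by dominated convergence, and~\eqref{eq:ev} follows by scaling.
\end{proof}

The second lemma is the core of the proof. It shows that any gap in the energy suffices to construct weak solutions, however fast the gap closes at the initial time.

\begin{lem}\label{lem:fill}
Let $(v,E)$ be a $\W$-energy-variational solution. Let $e\in C((0,T))$ be bounded, and assume $e-E\ge\kappa$ on $(0,T)$ for a positive nondecreasing function $\kappa$. Then for every $\delta>0$ there is a weak solution $u$ with
\begin{equation}\label{eq:fill}
u(0)=v(0),\qquad\E(u(t))=e(t)\ \text{ for all }t\in(0,T),\qquad\sup_t\|u(t)-v(t)\|_*\le\delta .
\end{equation}
If $\Omega$ is regular, $(\sigma_t)$ is a measure-valued solution belonging to $(v,E)$, and finitely many $f_i\in\F$ are given, we can also achieve
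\begin{equation}\label{eq:fill2}
\Big|\int_0^T\Big(\int_\Omega f_i(x,t,u)\dd x-\pair{\sigma_t,f_i(t)}\Big)\dd t\Big|\le\delta+C_i\|e-E\|_{L^1(0,T)}^{1/2},
\end{equation}
where $C_i$ depends only on $f_i$, $\Omega$, $T$ and an upper bound for $e$.
\end{lem}

\begin{proof}
Let $I=(0,T)$. Replacing $\kappa$ by $T^{-1}\int_0^t\kappa\dd\tau$, we may assume that it is continuous. By Lemma~\ref{lem:basic} we continue $(v,E)$ beyond $T$ with the constant energy $\E(v(T))$. We include $|\xi|^2$ among the $f_i$ and fix a small $\delta'>0$.

\emph{Step 1: Averaging in time.} Let $J=[a,b]\subset I$, and let $\chi\in C([0,T];[0,1])$ be positive on $[0,a)$ and zero on $[a,T]$. With a probability density $\eta\in C_c^\infty(0,1)$ and a small $\eps_0>0$, define
\[
\eps(t):=\eps_0\int_0^t\chi\kappa\dd\tau,\qquad\bar v(t):=\int_0^1v(t+\eps(t)z)\eta(z)\dd z .
\]
Then $\bar v\in C^1(I;H)\cap C_w([0,T];H)$ and $\bar v(0)=v(0)$, and $\bar v\to v$ in $C_w([0,T];H)$ as $\eps_0\to0$. For $\varphi\in\W$, the function $y(t)=\int_\Omega v(t)\cdot\varphi\dd x$ is Lipschitz, by~\eqref{eq:ev} for $\pm\varphi$, and
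\[
y'\ge L_\varphi(v\otimes v)-\K(\varphi)E\ge-\K(\varphi)E(0)\quad\text{a.e.}
\]
We have $\int_\Omega\partial_t\bar v\cdot\varphi\dd x=\int_0^1(1+\eps'z)\,y'(t+\eps z)\eta(z)\dd z$ and $0\le\eps'\le\eps_0\kappa$. If $\eps_0E(0)\le\frac12$, Jensen's inequality and the monotonicity of $E$ show that
\begin{equation}\label{eq:gap}
\int_\Omega\partial_t\bar v\cdot\varphi\dd x\ge L_\varphi(\bar v\otimes\bar v+\Gamma)-\K(\varphi)\Big(e-\frac\kappa2\Big)\qquad\text{for all }\varphi\in\W,\ t\in I
\end{equation}
holds with $\Gamma=0$. In particular, $\partial_t\bar v\perp\NN$. If only~\eqref{eq:fill} is sought, we keep $\Gamma=0$ and skip the next step.

\emph{Step 2: Choice of the oscillations.} The function $\eps$ is constant on $J$, and we may assume $b+\eps<T$ there. For $t\in J$, the Young measure $\bar\sigma_t=\int_0^1\sigma_{t+\eps z}\eta(z)\dd z$ depends continuously on $t$, has barycenter $\bar v(t)$ and energy at most $E(t)$, and satisfies the assumption of Lemma~\ref{lem:simple} with $g=\partial_t\bar v(t)$. We choose $J$ so large and $\eps_0$ so small that $\int_J\pair{\bar\sigma_t,f_i(t)}\dd t$ differs from $\int_I\pair{\sigma_t,f_i(t)}\dd t$ by less than $\delta'/2$.

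Fix $t_0\in J$, and take a simple approximation of $\bar\sigma_{t_0}$ from Lemma~\ref{lem:simple} with large index $k$. Let $\mu_x$ be its translate with mean zero. Let $\Gamma'\in C_c^\infty(\Omega;\Symp)$ agree with $\cov\mu_x$ on the corresponding cubes and be close to it in $L^1(\Omega)$. By~\eqref{eq:simple},
\[
\int_\Omega\partial_t\bar v(t_0)\cdot\varphi\dd x\ge L_\varphi(M_k)-\K(\varphi)\Big(\frac12\int_\Omega\tr M_k\dd x+\frac1k\Big).
\]
Here $M_k$ is arbitrarily close to $\bar v(t_0)\otimes\bar v(t_0)+\Gamma'$ in $L^1$, and the limit of the last bracket is at most $e(t_0)-\kappa(t_0)$. By continuity and~\eqref{eq:korn}, inequality~\eqref{eq:gap} thus holds with $\Gamma'$ for all $t$ near $t_0$. By~\eqref{eq:flip}, we can arrange in addition that $\int_\Omega\langle\mu_x,f_i(x,t,\bar v+\cdot)\rangle\dd x$ is within $\delta'/(4T)$ of $\pair{\bar\sigma_t,f_i(t)}$ for these $t\in J$.

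We divide $J$ into finitely many such intervals and multiply each $\Gamma'$ by a cut-off function in time that equals $1$ on most of its interval. This preserves~\eqref{eq:gap}, which is affine in $\Gamma$. We obtain $\Gamma\in C_c^\infty(\Omega\times I;\Symp)$ satisfying~\eqref{eq:gap}, disjoint closed boxes $G_l\subset\Omega\times I$, and finitely supported probability measures $\mu_l$ with mean zero and $\Gamma=\cov\mu_l$ on $G_l$. With $\mu_{x,t}=\mu_l$ on $G_l$ and $\mu_{x,t}=\delta_0$ elsewhere, they satisfy
\begin{equation}\label{eq:close}
\Big|\int_0^T\Big(\int_\Omega\langle\mu_{x,t},f_i(x,t,\bar v+\cdot)\rangle\dd x-\pair{\sigma_t,f_i(t)}\Big)\dd t\Big|<\delta' .
\end{equation}

\emph{Step 3: A strict triple.} Take a sequence of solenoidal $C_c^\infty$ fields that is dense in $H$, and let $P_k$ be the orthogonal projection onto the span of $\NN$ and its first $k$ members. For a smooth, locally finite partition of unity $(\chi_j)$ on $I$ with compact supports, set $\tilde v=\sum_j\chi_jP_{k_j}\bar v$. Then $\tilde v\in C^1(I;C^1(\Ob))$ and $\tilde v-\bar v\perp\NN$. If the $k_j$ are large enough, $\|\tilde v-\bar v\|_2+\|\partial_t(\tilde v-\bar v)\|_2$ lies below any prescribed positive continuous function on $I$. We choose this function to vanish at both ends of $I$, and so small that $\tilde v$ satisfies~\eqref{eq:close} and, by~\eqref{eq:korn}, also~\eqref{eq:gap} with $\kappa/4$ in place of $\kappa/2$.

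Now apply Lemma~\ref{lem:stress} with
\[
g=\partial_t\tilde v,\qquad A=\tilde v\otimes\tilde v+\Gamma,\qquad\bar\zeta=e-\frac12\int_\Omega\tr A\dd x,\qquad\zeta=\bar\zeta-\frac\kappa4,
\]
and add $\Gamma$ to the resulting stress. This gives a strict triple $(1,\tilde v,R)$ with $R>\Gamma$ and
\begin{equation}\label{eq:sub}
\int_\Omega\partial_t\tilde v\cdot\varphi\dd x=\int_\Omega(\tilde v\otimes\tilde v+R):D\varphi\dd x\quad(\varphi\in\W),\qquad\E(\tilde v)+\frac12\int_\Omega\tr R\dd x=e .
\end{equation}

\emph{Step 4: Conclusion.} We apply Lemma~\ref{lem:lam} in each box $G_l$, if there are any. The new strict triple $(1,v^+,R^+)$ still satisfies~\eqref{eq:sub}. Let $u$ be obtained from it by Lemma~\ref{lem:ci}, with a tolerance below $\delta'$ that vanishes at both ends of $I$. By~\eqref{eq:ci} and~\eqref{eq:sub}, $u$ extends to a weak solution on $[0,T]$, and~\eqref{eq:fill} holds if all parameters are small enough.

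In the situation of Step~2, Lemma~\ref{lem:lam} and~\eqref{eq:close} allow us to ensure that the left-hand side of~\eqref{eq:fill2}, with $v^+$ in place of $u$, is less than $\delta'$. For the integrand $|\xi|^2$ this gives
\begin{align*}
\int_0^T\|u-v^+\|_2^2\dd t&\le\int_0^T\!\!\int_\Omega\tr R^+\dd x\dd t+T\delta'=\int_0^T\big(2e-\|v^+\|_2^2\big)\dd t+T\delta'\\
&\le2\|e-E\|_{L^1(0,T)}+(1+T)\delta' .
\end{align*}
Together with~\eqref{eq:flip}, this proves~\eqref{eq:fill2} for small $\delta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(a) and (b)]
Statement~\ref{v} implies~\ref{iv} by Lemma~\ref{lem:basic}, and~\ref{iv} implies~\ref{i} since $\V\subset\W$. If $\Omega$ is regular, \ref{i} implies~\ref{iv} by Lemma~\ref{lem:test}, because $\E(v)-E\le0$.

Assume~\ref{iv}. If $\E(v)=E$ on $[0,T)$, then $v$ is a weak solution and we take $v_k=v$. Otherwise let
\[
t_*:=\inf\{t\in[0,T)\mid\E(v(t))<E(t)\},\qquad E_*:=E(t_*).
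\]
Then $v$ is a weak solution on $[0,t_*]$. Choose $t_j\to t_*$, not necessarily distinct, with $\E(v(t_j))<E(t_j)$. Let $(v^j,E^j)$ agree with $(v,E)$ on $[0,t_j)$ and continue from $v(t_j)$ with the constant energy $\E(v(t_j))<E_*$, as provided by Lemma~\ref{lem:basic}. The mixture
\[
(v',E'):=\sum_{j\ge1}2^{-j}(v^j,E^j)
\]
is a $\W$-energy-variational solution with $v'=v$ on $[0,t_*]$. Moreover, $E'(t)<E_*$ for \emph{every} $t>t_*$, since $t_j<t$ for some $j$. For $\vartheta\in(0,1)$ we set $(v_\vartheta,E_\vartheta):=(1-\vartheta)(v,E)+\vartheta(v',E')$ and
\[
e_\vartheta(t):=\vartheta E_*+(1-\vartheta)\int_0^1E\big(t-\vartheta z(t-t_*)\big)\dd z,\qquad t\in(t_*,T).
\]
The function $e_\vartheta$ is continuous, nonincreasing and at most $E_*$, and $e_\vartheta\to E$ a.e.\ as $\vartheta\to0$. Furthermore, $e_\vartheta-E_\vartheta\ge\vartheta(E_*-E')$, and the right-hand side is positive and nondecreasing. We may therefore apply Lemma~\ref{lem:fill} to $(v_\vartheta,E_\vartheta)$ on $[t_*,T]$ with $\vartheta=\delta=1/k$. Let $v_k$ equal $v$ on $[0,t_*]$ and the resulting weak solution on $[t_*,T]$. Then
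\begin{equation}\label{eq:profile}
\E(v_k)=E\ \text{ on }[0,t_*),\qquad\E(v_k(t_*))\le E_*,\qquad\E(v_k)=e_{1/k}\ \text{ on }(t_*,T).
\end{equation}
The monotonicity extends to $t=T$ by lower semicontinuity, and~\ref{v} follows.

Finally, let $\Omega$ be regular and let $(\sigma_t)$ belong to $(v,E)$. At almost all times with $\E(v)=E$, strict convexity forces $\nu^o=\delta_v$ and $\lambda=0$, so only the interval $(t_*,T)$ matters. Since~\ref{iv} implies~\ref{iii}, there is a measure-valued solution $(\sigma'_t)$ belonging to $(v',E')$. In the construction above we also require~\eqref{eq:fill2} for $(1-\vartheta)\sigma_t+\vartheta\sigma_t'$ and the first $k$ members of a countable dense family of integrands. As $\|e_\vartheta-E_\vartheta\|_{L^1(t_*,T)}\to0$, the sequence $(v_k)$ generates $(\sigma_t)$.
\end{proof}

\begin{cor}[Existence and uniqueness of weak solutions]\label{cor:ex}
Let $\Omega$ be the torus or a bounded Lipschitz domain, and let $v_0\in H$.
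\begin{enumerate}[label=(\alph*)]
\item There is a weak solution with $\E(v(t))=\E(v_0)$ for all $t\in[0,T)$ with at most one exception.
\item There is a weak solution on $[0,\infty)$ with $\E(v(t))\le\E(v(s))$ for all $0\le s<t$.
\item The number of weak solutions on $[0,T]$ with $\E(v)\le\E(v_0)$ is one or infinite. If it is one, there is only one $\W$-energy-variational solution with $E(0)=\E(v_0)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (a), apply~\eqref{eq:profile} to the solution from Lemma~\ref{lem:basic}\,(c), for which $e_\vartheta\equiv\E(v_0)$.

For (b), order by extension the weak solutions with datum $v_0$ and nonincreasing energy that are defined on intervals $[0,\tau]$ or $[0,\tau)$. By Zorn's lemma there is a maximal one. Suppose that its endpoint $\tau$ is finite. By~\eqref{eq:M} it has a weak limit at $\tau$, and its energy is nonincreasing on $[0,\tau]$ by lower semicontinuity. The solution from (a) with datum $v(\tau)$ has constant energy on some initial interval, so it yields a proper extension. This is a contradiction.

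For (c), the velocities of the $\W$-energy-variational solutions with $E(0)=\E(v_0)$ form a convex set. By Theorem~\ref{thm:main}, the weak solutions in question are a dense subset of it. If this subset is finite, both sets consist of a single point, and~\ref{v} determines $E$.
\end{proof}

\begin{remark}
On the torus, part (a) with a null set of exceptional times is due to~\cite{DW}, where a criterion for nonuniqueness related to (c) is also announced. The exceptional time in~\ref{v} cannot be dropped in general, since Definition~\ref{def:ev} allows $E(0)>\E(v_0)$. All our statements concern the total energy, and we make no claim about the local energy inequality.
\end{remark}

\section{The incompressible Euler equations in a rough domain}\label{sec:rough}

The domain in Theorem~\ref{thm:main}\,(c) has a boundary that spirals around a line. A field in $\V$ can stretch this line only if it also shears strongly, whereas bounded limits of such fields are free of this constraint.

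\begin{proof}[Proof of Theorem~\ref{thm:main}\,(c)]
Write $x=(x',x_4)$ with $x'=(y,z)\in\R^2\times\R$. For a large parameter $a\ge2$, set
\[
\hat y:=ay_1+iy_2\in\mathbb C,\qquad g(y):=c\im\big(\hat y\,|\hat y|^{-i}\big),\qquad g(0):=0,
\]
where $c=c(a)>0$ is so small that $|\nabla g|\le1$ and $|\nabla^2g|\le1/|y|$. The map $\Psi(x)=(y,z+g(y),x_4)$ preserves volume, and
\[
\Omega:=\Psi\big(\{|y|<2,\ 0<z<2,\ |x_4|<2\}\big)
\]
is a bounded Lipschitz domain. With $\Theta(\zeta):=\zeta-i\re\zeta$, which is real-linear and injective, we have
\[
\nabla g(y)\cdot h=c\im\big(\hat y\,|\hat y|^{-i}\,\Theta(\hat h/\hat y)\big).
\]
Let $Jy:=(-y_2/a,\,ay_1)$, so that $\widehat{Jy}=i\hat y$, and let $Ax':=(y+Jy,z)$. Since $\Theta(1+i)=1$, it follows that $\nabla g\cdot(y+Jy)=g$. The constants $C_0,C_1,C_2$ below are independent of $a$.

\emph{Step 1: Rigidity of $\V$.} Let $\varphi\in\V$ and fix $|x_4|<2$. For small $y\ne0$, the boundary condition reads $\varphi_z=\nabla g\cdot\varphi_y$ at the point $(y,g(y),x_4)$. The graph of $g$ is invariant under dilation by $e^{2\pi}$. Blowing up, we see that the constant field $(\varphi_y,\varphi_z)(0,x_4)$ satisfies this condition for all $y\ne0$. Along a ray $\hat y=e^\tau\omega$ with $|\omega|=1$, the left-hand side is constant, while the right-hand side is a harmonic of frequency one in $\tau$. Hence the constant field vanishes.

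Blowing up once more, we find that the linearization $x'\mapsto(By+zp,\ l\cdot y+\beta z)$ of $(\varphi_y,\varphi_z)$ at $(0,x_4)$ satisfies the condition, too. Along the same rays, this means
\[
\frac{l\cdot y}{e^\tau}+\beta c\im(e^{-i\tau}\omega)=c\im\big(e^{-i\tau}\omega\,\Theta(\widehat{By}/\hat y)\big)+c^2\im(e^{-i\tau}\omega)\im\big(e^{-i\tau}\omega\,\Theta(\hat p/\omega)\big).
\]
Comparing the frequencies $2$, $0$ and $1$ in turn gives $p=0$, $l=0$ and $\widehat{By}=\beta(1+i)\hat y$. The linearization thus equals $\beta A$. At $(0,x_4)$ we get $\partial_4\varphi_4=-3\beta$ and $(D\varphi)_{12}=\frac\beta2(a-\frac1a)$.

Fix $b\in C_c^\infty(-2,2)$ with $\int(b')^2=1$, and let $\ell(\varphi):=\int b''(x_4)\varphi_4(0,x_4)\dd x_4$. Integration by parts shows $|\ell(\varphi)|\le C_0\K(\varphi)/a$ for $\varphi\in\V$. We replace the evaluation at $x'=0$ by an average over a small ball near $0$ inside the cross-section of $\Omega$. The new functional is represented by some $f\in H$. Both functionals vanish on rigid motions. By~\eqref{eq:korn} and Morrey's embedding, their difference on $\W$ is at most $\K(\varphi)/a$ if the ball is close enough to $0$. In particular,
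\begin{equation}\label{eq:fV}
\Big|\int_\Omega f\cdot\varphi\dd x\Big|\le\frac{C_1}a\K(\varphi)\qquad\text{for all }\varphi\in\V .
\end{equation}

\emph{Step 2: A further test function.} Fix $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ near $0$, set $W(x')=\frac13\chi(|x'|^2)x'$, and define
\[
\psi_0:=\big(-b'(x_4)W,\ b(x_4)\dv_{x'}W\big),\qquad\psi_j:=\psi_0-\tfrac13b'(x_4)\,\chi\big(j^2(|\hat y|^2+z^2)\big)(Jy,0,0)
\]
for $j\ge1$. These fields are smooth, solenoidal, tangent to $\{z=0\}$ and uniformly Lipschitz, and their $y$-components are $O(|y|)$. Hence the fields $\varphi_j:=(\nabla\Psi\,\psi_j)\circ\Psi^{-1}$, $j\ge0$, are solenoidal, tangent to $\partial\Omega$ and uniformly Lipschitz. Moreover, $D\varphi_j\to D\varphi_0$ a.e., $\K(\varphi_0)\le C_2$ and $\ell(\varphi_0)=-1$. For large $a$ we conclude that
\begin{equation}\label{eq:fW}
\int_\Omega f\cdot\varphi_0\dd x\le-\frac12 .
\end{equation}
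For $j\ge1$, the identity $\nabla g\cdot(y+Jy)=g$ gives $\varphi_j=(-\frac13b'Ax',b)$ near the line $x'=0$. So $\varphi_j$ is smooth outside a compact subset of $\Omega$. Let $\phi\in C_c^\infty(\Omega)$ equal $1$ near this set, and write the mean-free function $\nabla\phi\cdot\varphi_j$ as $\dv w$ with $w\in C_c^\infty(\Omega;\R^4)$. Then $\varphi_j$ is the sum of an element of $\V$ and the compactly supported solenoidal field $\phi\varphi_j-w$, which can be mollified. By dominated convergence, the identity~\eqref{eq:M} with $M=v\otimes v\dd x$ extends from $\V$ to every $\varphi_j$, and then to $\varphi_0$. By Lemma~\ref{lem:basic}\,(b), every limit $(v,E)$ of such solutions satisfies~\eqref{eq:ev} for $\varphi_0$.

\emph{Step 3: The solution.} Let $E:\equiv2C_1/a$ and $t_1\in(0,T)$. Lemma~\ref{lem:ci}, applied to $(1,0,\frac{E}2I_4)$ on $(-1,t_1)$, gives a weak solution $v$ on $[0,t_1]$ with $\E(v)=E$ on $[0,t_1)$ and $v(t_1)=0$. We continue it by $v(t)=(t-t_1)f$. If $T-t_1$ is small, then $\E(v)\le E$ and $L_\varphi(v\otimes v)\le\frac12\K(\varphi)E$ on $[t_1,T]$. By~\eqref{eq:fV}, the pair $(v,E)$ satisfies~\ref{i}, and $E\equiv\E(v(0))$. On the other hand, \eqref{eq:ev} for $\varphi_0$ on $[t_1,T]$ would imply $\int_\Omega f\cdot\varphi_0\dd x\ge-2C_1C_2/a$. This contradicts~\eqref{eq:fW} for large $a$.
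\end{proof}

\section{Isentropic Euler equations on the torus}\label{sec:comp}

Let $\Omega=\T^d$ and $\gamma>1$. For $U=(\rho,m)$ we consider the system
\begin{equation}\label{eq:isen}
\partial_t\rho+\dv m=0,\qquad\partial_tm+\dv F(U)=0,\qquad F(U):=\frac{m\otimes m}\rho+\rho^\gamma I_d,
\end{equation}
with the energy $\E(U)=\int_\Omega\frac{|m|^2}{2\rho}+\frac{\rho^\gamma}{\gamma-1}\dd x$. As usual, finite energy includes that $\rho\ge0$ and that $m=0$ where $\rho=0$. The regularity weight from~\cite{EL,ELW} is
\[
\K_\gamma(\varphi):=\max\big\{\K(\varphi),\ (\gamma-1)\|(\dv\varphi)_-\|_\infty\big\}.
\]

\begin{dfn}\label{def:comp}
Let $U\in C_w([0,T];L^\gamma\times L^{2\gamma/(\gamma+1)})$ have bounded energy and satisfy the continuity equation in the sense of distributions. It is a \emph{weak solution} if it also satisfies the momentum equation in this sense. The pair $(U,E)$ is an \emph{energy-variational solution} if $E\ge\E(U)$ is finite, nonincreasing and right-continuous on $[0,T)$, and if
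\begin{equation}\label{eq:evc}
\int_\Omega m\cdot\varphi\dd x\Big|_s^t\ge\int_s^t\Big(\int_\Omega F(U):D\varphi\dd x+\K_\gamma(\varphi)[\E(U)-E]\Big)\dd\tau
\end{equation}
for all $s<t$ and $\varphi\in C^1(\T^d;\R^d)$.
\end{dfn}

\begin{remark}[Known properties]\label{rem:comp}
As in Remark~\ref{rem:def}, this is the periodic version of~\cite[Def.~4.1]{ELW}. The functional $\int_\Omega F(U):D\varphi\dd x+\K_\gamma(\varphi)\E(U)$ is nonnegative, convex and lower semicontinuous. Every datum $U_0$ of finite energy has a solution with $E(0)=\E(U_0)$, see~\cite[Sec.~2 and~5]{EL}, and we may raise $E$ to this constant. Hence Lemma~\ref{lem:basic} holds for~\eqref{eq:isen}. In particular, limits of weak solutions in the sense of Theorem~\ref{thm:main}\,\ref{v} are energy-variational solutions. Moreover, by~\cite[Thm.~4.4]{ELW}, whose proof carries over to the torus without change, every energy-variational solution satisfies $\partial_tm+\dv(F(U)+\mathfrak R_1+\mathfrak R_2I_d)=0$ with a matrix-valued measure $\mathfrak R_1(t)\ge0$ and a scalar measure $\mathfrak R_2(t)\ge0$ such that
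\begin{equation}\label{eq:defect}
\tfrac12\tr\mathfrak R_1(\T^d)+\tfrac1{\gamma-1}\mathfrak R_2(\T^d)\le E-\E(U)\qquad\text{a.e.\ in }(0,T).
\end{equation}
\end{remark}

\begin{thm}\label{thm:comp}
Let $d\ge2$ and $\gamma>1$.
\begin{enumerate}[label=(\alph*)]
\item Let $\gamma\le1+2/d$, and let $(U,E)$ be an energy-variational solution with positive mass. Then there are weak solutions $U_k$ with $U_k(0)=U(0)$ whose energy is at most $E(0)$ and nonincreasing apart from at most one time, such that
\begin{equation}\label{eq:limc}
U_k\to U\ \text{ in }C_w([0,T];L^\gamma\times L^{2\gamma/(\gamma+1)}),\qquad\E(U_k)\to E\ \text{ a.e.}
\end{equation}
\item Let $\gamma>1+2/d$. Then there is an energy-variational solution with positive mass and $E(0)=\E(U(0))$ for which no sequence of weak solutions with uniformly bounded energy satisfies~\eqref{eq:limc}.
\end{enumerate}
\end{thm}

\begin{proof}
(a) The proof that~\ref{iv} implies~\ref{v} in Theorem~\ref{thm:main} used only Lemma~\ref{lem:basic} and assertion~\eqref{eq:fill}. It thus suffices to prove the analogue of~\eqref{eq:fill}. Let $e-E\ge\kappa$ as there, with $\kappa$ continuous, and continue the solution beyond $T$. By assumption, $c_\gamma:=\frac1{\gamma-1}-\frac d2\ge0$. In view of~\eqref{eq:defect}, the measure $M=F(U)+\mathfrak R_1+\mathfrak R_2I_d\ge F(U)$ satisfies
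\begin{equation}\label{eq:convex}
\frac12\tr M(\T^d)+c_\gamma\int_\Omega\rho^\gamma\dd x=\E(U)+\frac12\tr\big(M-F(U)\big)(\T^d)\le E,
\end{equation}
and the left-hand side is convex in $(\rho,M)$.

Set $\eps(t)=\eps_0\int_0^t\int_0^s\kappa\dd\tau\dd s$, so that $0\le\eps',\eps''\le C\eps_0\kappa$. For $y\in\R^d$ and $z\in(0,1)$, let $a=1+\eps'z$ and $b=\eps'y$, and define
\[
\rho^{y,z}=\rho,\qquad m^{y,z}=am+\rho b,\qquad M^{y,z}=a^2M+a(m\otimes b+b\otimes m)+\rho\,b\otimes b,
\]
where $\rho$, $m$ and $M$ are evaluated at $(x-\eps(t)y,\,t+\eps(t)z)$. The chain rule gives
\[
\partial_t\rho^{y,z}+\dv m^{y,z}=0,\qquad\partial_tm^{y,z}+\dv M^{y,z}=\eps''(zm+\rho y)
\]
in the sense of distributions. Since $a\ge1$, we also have $M^{y,z}\ge F(\rho^{y,z},m^{y,z})$.

We average in $z$ with a probability density in $C_c^\infty(0,1)$ of mean $\bar z$, and in $y$ with a Gaussian of mean $-\bar z\int_\Omega m\dd x/\int_\Omega\rho\dd x$. This vector does not depend on time, because mass and momentum are conserved. The averages $\tilde U=(\tilde\rho,\tilde m)$ and $\tilde M$ are continuous on $\T^d\times(0,T]$. They satisfy $\tilde\rho>0$, $\|\tilde U-U\|_*\le C(\eps+\eps')$, the continuity equation, and $\partial_t\tilde m+\dv\tilde M=f$. Here $f$ is continuous, $\|f\|_1\le C\eps''$, and $\int_\Omega f\dd x=0$ by the choice of the Gaussian. Jensen's inequality, \eqref{eq:convex} and the monotonicity of $E$ yield
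\[
\tilde M\ge F(\tilde U),\qquad\E(\tilde U)+\frac12\int_\Omega\tr\big(\tilde M-F(\tilde U)\big)\dd x\le E+C\eps' .
\]

To absorb $f$ we need a stress that is positive semidefinite. For $g\in C(\T^d)$ and $k\in\mathbb Z^d$ let
\[
A_kg(x):=\int_0^1g(x+\tau k)\dd\tau,\qquad S_kg(x):=\Big(A_k|g|(x)+\int_0^1\tau g(x+\tau k)\dd\tau\Big)k\otimes k\ge0 .
\]
Then $\dv S_kg=(g-A_kg)k$. Let $g$ have mean zero, let $\mathbf e_j$ be the standard basis, and set $g_j=A_{\mathbf e_j}\cdots A_{\mathbf e_1}g$. Then $g_d=0$ and $A_{\mathbf e_1\pm\mathbf e_j}g_{j-1}=g_j$ for $j\ge2$, so that
\[
g\,\mathbf e_1=\dv\Big(S_{\mathbf e_1}g+\frac12\sum_{j=2}^d\big(S_{\mathbf e_1+\mathbf e_j}g_{j-1}+S_{\mathbf e_1-\mathbf e_j}g_{j-1}\big)\Big).
\]
Treating each component of $-f$ in this way, we obtain a continuous $S\ge0$ with $\dv S=-f$ and $\|S\|_1\le C\eps''$. For small $\eps_0$ there is hence a continuous function $c(t)>0$ such that $R:=\tilde M-F(\tilde U)+S+cI_d$ satisfies
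\[
\partial_t\tilde m+\dv\big(F(\tilde U)+R\big)=0,\qquad\E(\tilde U)+\frac12\int_\Omega\tr R\dd x=e .
\]
We apply Lemma~\ref{lem:ci} to the strict triple $(\tilde\rho,\tilde m,R)$, with a small tolerance that vanishes at $0$ and $T$. Then $(\tilde\rho,\hat m)$ is the required weak solution.

(b) We construct a vacuum bubble that is kept open by the pressure defect $\mathfrak R_2$. Let $B=B_{1/8}(0)$, $B^c=\T^d\setminus B$, $\bar\rho=|B^c|$ and $0<t_1<t_2<T$. For $t\ge t_2$ we set
\[
\rho=\mathbf 1_{B^c},\qquad m=0,\qquad E=\frac1{\gamma-1}.
\]
Here~\eqref{eq:evc} holds because $\int_{B^c}\dv\varphi\dd x=-\int_B\dv\varphi\dd x\le\K_\gamma(\varphi)\frac{|B|}{\gamma-1}$.

To reach this state, solve $\Delta q=\mathbf 1_{B^c}-\bar\rho$, and let $h\in C^\infty([t_1,t_2];[0,1])$ equal $1$ near $t_1$ and $0$ near $t_2$. On $[t_1,t_2]$ we set $\rho=h^2\bar\rho+(1-h^2)\mathbf 1_{B^c}$ and $m=(h^2)'\nabla q$. The continuity equation holds, and $|m|^2/\rho$ is bounded. For a large constant $C$, the stress $R=(C-(h^2)''q)I_d-F(U)$ is positive semidefinite and satisfies $\partial_tm+\dv(F(U)+R)=0$. Thus~\eqref{eq:evc} holds on $[t_1,t_2]$ with a large constant $E=E_0>\frac1{\gamma-1}$. Finally, Lemma~\ref{lem:ci}, applied to $(\bar\rho,0,cI_d)$ on $(-1,t_1)$ with a suitable $c>0$, gives a weak solution with energy $E_0$ on $[0,t_1)$ and with $U(t_1)=(\bar\rho,0)$. The three pieces form an energy-variational solution with $E(0)=\E(U(0))$.

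Suppose that weak solutions $U_k$ with uniformly bounded energy satisfy~\eqref{eq:limc}, and fix a compact interval $J\subset(t_2,T)$. Serre's inequality~\cite{Serre} states that
\[
\int_{\R^{d+1}}(\det A)^{1/d}\le C\|\operatorname{Div}A\|_{L^1}^{(d+1)/d}
\]
for smooth, compactly supported fields $A$ of symmetric positive semidefinite matrices of size $d+1$, where $\operatorname{Div}$ is the row-wise divergence. By mollification and Fatou's lemma, it extends to $A,\operatorname{Div}A\in L^1$. We apply it to smooth cut-offs of
\[
\begin{pmatrix}F(U_k)&m_k\\ m_k^T&\rho_k\end{pmatrix},
\]
which is divergence-free in $(x,t)$ and has determinant $\rho_k^{1+\gamma d}$. It follows that $(\rho_k)$ is bounded in $L^{\gamma+1/d}(\T^d\times J)$. Along a subsequence, $\rho_k^\gamma\rightharpoonup\bar p$ in $L^1(\T^d\times J)$, and $m_k\otimes m_k/\rho_k$ converges weakly* to a measure $\mathfrak K\ge0$. We have $\bar p\ge1$ on $B^c\times J$ by convexity, and $\bar p=0$ on $B\times J$ because $\rho_k\to0$ in $L^1$ there.

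Let $\varphi(x)=\chi(|x|)x$, where $\chi$ is smooth and nonincreasing, equals $1$ exactly on $[0,\frac18]$, and vanishes beyond $\frac14$. Then $D\varphi\le I_d$ everywhere, $\dv\varphi=d$ in $B$, and $\dv\varphi<d$ outside $\overline B$. The convergence of the energies and the momentum equation tested with $\varphi$ give
\begin{align*}
\frac{\gamma-1}2\tr\mathfrak K(\T^d\times J)+\int_J\!\int_{B^c}(\bar p-1)\dd x\dd t&=|B||J|,\\
\int_{\T^d\times J}D\varphi:\mathrm d\mathfrak K+\int_J\!\int_{B^c}(\bar p-1)\dv\varphi\dd x\dd t&=d|B||J| .
\end{align*}
Subtracting the second identity from $d$ times the first one, we arrive at
\[
\Big(\frac{d(\gamma-1)}2-1\Big)\tr\mathfrak K(\T^d\times J)+\int_J\!\int_{B^c}(\bar p-1)(d-\dv\varphi)\dd x\dd t\le0 .
\]
Since $\gamma>1+2/d$, this forces $\mathfrak K=0$ and $\bar p=1$ on $B^c\times J$. The first identity then reads $|B||J|=0$, which is a contradiction.
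\end{proof}

\begin{cor}[Existence of weak solutions]\label{cor:comp}
Let $d\ge2$ and $1<\gamma\le1+2/d$. For every datum of finite energy, the system~\eqref{eq:isen} has a weak solution on $\T^d\times[0,\infty)$ with $\E(U(t))\le\E(U(s))$ for all $0\le s<t$. Parts (a) and (c) of Corollary~\ref{cor:ex} hold for~\eqref{eq:isen} as well.
\end{cor}

\begin{proof}
If the mass vanishes, then $U=0$. Otherwise the proof of Corollary~\ref{cor:ex} applies, with Remark~\ref{rem:comp} and Theorem~\ref{thm:comp}\,(a) in place of Lemma~\ref{lem:basic} and Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The range of exponents is the one in which~\cite{CVY} obtained solutions for a dense set of data. It contains $\gamma=5/3$ for $d=3$ and $\gamma=2$ for $d=2$. Theorem~\ref{thm:comp}\,(b) shows that it is sharp for the equivalence. We do not know whether Corollary~\ref{cor:comp} remains true for $\gamma>1+2/d$.
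\end{remark}

\end{document}
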